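\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\on{\operatorname}
\newcommand\CC{\mathbb C}
\newcommand\QQ{\mathbb Q}
\newcommand\PP{\mathbb P}
\newcommand\LL{\mathbb L}
\newcommand\VV{\mathbb V}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cN{\mathcal N}
\newcommand\cG{\mathcal G}
\newcommand\Hur{\on{Hur}}
\newcommand\Conf{\on{Conf}}
\newcommand\Sym{\on{Sym}}
\newcommand\Fil{\on{Fil}}
\newcommand\ord{\on{ord}}
\newcommand\ch{\on{ch}}
\newcommand\PGL{\on{PGL}}
\newcommand\SL{\on{SL}}
\newcommand\sD{\mathsf D}

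\begin{document}

\title{Motivic Stabilization Fails for Hurwitz Spaces of Degree at Least Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Landesman, Vakil, and Wood proved that for $d\le 5$ the normalized class of the Hurwitz space of simply branched degree $d$ covers of $\PP^1$ converges in the completed Grothendieck ring of varieties as the genus grows. They asked what happens for $d\ge 6$. We show that in characteristic zero the limit does not exist for any $d\ge 6$. It follows that these spaces are not piecewise isomorphic to configuration spaces up to large codimension. The obstruction is a logarithmic form of top degree whose weight exceeds its degree by a bounded amount. We construct it in degree six from the quadrics containing the fibers of a cover, and carry it to higher degrees by a residue argument.
\end{abstract}

\maketitle

\section{Introduction}

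Fix a field $k$ of characteristic zero. Write $K_0(\on{Var}_k)$ for the Grothendieck ring of varieties, $\LL$ for the class of $\mathbb A^1$, and $\hat K$ for the completion of $K_0(\on{Var}_k)[\LL^{-1}]$ with respect to dimension. Let $\Hur_{d,g}$ be the space of simply branched maps $C\to\PP^1$ of degree $d$, where $C$ is a smooth connected curve of genus $g$. The target is fixed and the branch points are not ordered. For $d\ge3$ this is a smooth variety of dimension
$$n=2g+2d-2,$$
finite \'etale over the space $\Conf_n$ of $n$-element subsets of $\PP^1$.

Landesman, Vakil, and Wood \cite[Theorem A]{LVW} proved that for $2\le d\le5$,
\begin{equation}\label{limit}
\lim_{g\to\infty}\frac{[\Hur_{d,g}]}{\LL^n}=1-\LL^{-2}\quad\text{in }\hat K.
\end{equation}
The right side equals $[\Conf_n]/\LL^n$ for all $n\ge3$. Their theorem is a motivic version of the results of Davenport--Heilbronn and Bhargava on the density of discriminants of number fields of degree at most five, and Bhargava has conjectured that those results extend to every degree \cite{Bhargava}. For $d\ge6$, four questions comparing $\Hur_{d,g}$ with $\Conf_n$ as $g\to\infty$ are listed in \cite[Section 1]{LVW}:
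\begin{enumerate}
\item Are their point counts over $\mathbb F_q$ asymptotically equal?
\item Is their stable cohomology the same?
\item Do their normalized classes have the same limit in $\hat K$?
\item Are they piecewise isomorphic outside subsets whose codimension tends to infinity?
\end{enumerate}
The authors regard positive answers as progressively less plausible. Landesman and Levy \cite{LL1,LL2} have since proved homological stability for Hurwitz spaces, computed the stable rational homology, and applied this to counting extensions of $\mathbb F_q(t)$ for large $q$. That work bears on (1) and (2). We know of no earlier answer to (3) or (4) in any degree $d\ge6$.

In this paper we answer (3) and (4) negatively for every $d\ge6$ (Theorem \ref{mainthm} and Corollary \ref{maincor}). In fact the sequence in (\ref{limit}) has no limit at all, so the range $d\le5$ in \cite{LVW} is exact. We also find that the number of $\mathbb F_q$-points of $\Hur_{d,g}$ fails to be a polynomial in $q$ for infinitely many $g$.

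The proof has two independent parts. The first produces a logarithmic form of bounded weight on spaces of sextic covers (Theorem \ref{sexticthm}). The second is topological, and transfers the resulting Hodge numbers from degree $d$ to degree $d+1$ (Theorem \ref{sheetthm}).

\section{Statements and Motivation}

Let $\Fil^c\subset K_0(\on{Var}_k)[\LL^{-1}]$ be the subgroup generated by the classes $[X]/\LL^r$ with $\dim X\le r-c$, so that
$$\hat K=\varprojlim K_0(\on{Var}_k)[\LL^{-1}]/\Fil^c.$$
(In \cite{LVW} one also identifies the source and target of a universally bijective morphism. This adds no relations in characteristic zero.)

\begin{thm}[Failure of stabilization]\label{mainthm}
Let $d\ge6$ and $c=d^2+3d-48$. As $g$ varies, the classes $[\Hur_{d,g}]/\LL^n$ take infinitely many values modulo $\Fil^{c+1}$. In particular they do not converge in $\hat K$.
\end{thm}

\begin{cor}\label{maincor}
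With $d$ and $c$ as above, both of the following hold for infinitely many $g$.
\begin{enumerate}
\item[(a)] $\Hur_{d,g}$ and $\Conf_n$ cannot be made piecewise isomorphic by removing closed subsets of codimension greater than $c$.
\item[(b)] No polynomial in $q$ gives $\#\Hur_{d,g}(\mathbb F_q)$ for all finite fields $\mathbb F_q$ of large characteristic.
\end{enumerate}
\end{cor}

For $d=6$ we have $c=6$, and the corollary holds for all large $g\equiv 11\bmod 24$.

Both statements come from one Hodge number. To run an induction on $d$ we allow marked points on the target. From now on all varieties are complex.

\begin{defn}
Let $d\ge3$, let $n\ge 2d-2$ be even, and let $j\ge0$. Let $U_{d,n,j}$ parametrize, up to $\PGL_2$, connected simply branched covers of $\PP^1$ of degree $d$, with an ordering $z_1,\dots,z_n$ of the branch points and $j$ further distinct points $x_1,\dots,x_j\in\PP^1$. This variety is finite \'etale over $M_{0,n+j}$, hence smooth and affine of dimension $N=n+j-3$. Put
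$$T_{d,n,j}=H^N(U_{d,n,j},\QQ)^{S_n},\qquad \nu(d,n,j)=\min\{q: h^{N,q}(T_{d,n,j})\neq0\},$$
with $\nu=\infty$ if there is no such $q$.
\end{defn}

\begin{lem}\label{criterion}
If $\nu(d,n,0)\le c$ for infinitely many $n$, then the conclusions of Theorem \ref{mainthm} and Corollary \ref{maincor} hold for this $d$ and this $c$.
\end{lem}

\begin{proof}
The Hodge--Deligne polynomial is a ring homomorphism $E:K_0(\on{Var}_k)[\LL^{-1}]\to\mathbb Z[u^{\pm1},v^{\pm1}]$ with $E(\LL)=uv$. It sends $\Fil^{c+1}$ into $(uv)^{-c-1}\mathbb Z[u^{-1},v^{-1}]$. As $\Hur_{d,g}$ is defined over $\QQ$, we may compute $E(\Hur_{d,g})$ over $\CC$.

Let $U=U_{d,n,0}$. Ordering the branch points replaces $\Hur_{d,g}$ by a $\PGL_2$-torsor over $U$. The action of $S_n$ commutes with that of the connected group $\PGL_2$, so it is trivial on the cohomology of the fibers. The Leray spectral sequence and Poincar\'e duality give
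$$\frac{E(\Hur_{d,g})}{(uv)^n}=\bigl(1-(uv)^{-2}\bigr)P_n,\qquad P_n=\sum_{i,p,q}(-1)^i\,h^{p,q}\bigl(H^i(U)^{S_n}\bigr)\,u^{-p}v^{-q}.$$
We have $h^{N,q}(H^i(U))=0$ for $i<N$, and $H^i(U)=0$ for $i>N$ because $U$ is affine. So no cancellation affects the coefficient of $u^{-N}v^{-q}$ in $P_n$, which is $(-1)^Nh^{N,q}(T_{d,n,0})$.

By hypothesis, the reductions of the $P_n$ modulo $v^{-c-1}$ have unbounded degree in $u^{-1}$, so they take infinitely many values. Since $1-(uv)^{-2}$ is a unit in $\mathbb Z[u^{-1},v^{-1}]/(v^{-c-1})$, the conclusion of Theorem \ref{mainthm} follows.

Now take $n$ with $\nu(d,n,0)\le c<N$. A piecewise isomorphism as in (a) would give $P_n\equiv1$ modulo $v^{-c-1}$, which is false. A polynomial point count would make $E(\Hur_{d,g})$, and hence $P_n$, a polynomial in $(uv)^{\pm1}$, by a theorem of Katz \cite{Katz}. This is false as well.
\end{proof}

\begin{rem}
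There is no conflict with homological stability, because the classes we use lie in the middle degree $N$, far outside the stable range. Their weight tends to infinity with $n$. Convergence in $\hat K$, however, constrains the classes of type $(p,q)$ as soon as one of $p$ and $q$ is bounded.
\end{rem}

The number six enters through the canonical bundle. For sextic covers, and suitable $n$, it is the square of a determinant of cohomology, which lets us write down top forms as products of two determinants.

The same threshold appears in algebra. Ellenberg, Tran, and Westerland \cite{ETW} express the cohomology of Hurwitz spaces through quantum shuffle algebras, and Ma \cite{Ma} describes the weight filtration in those terms. The associated Nichols algebras are finite-dimensional for $d\le5$, and were recently shown to be infinite-dimensional for $d\ge6$ \cite{AAHLRV}. We do not use these results.

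Section 3 sets up the bundle of quadrics of a sextic cover and proves the formula for the canonical bundle. Section 4 constructs the logarithmic forms. Section 5 passes to higher degrees and finishes the proof.

\section{Preliminaries on Sextic Covers}

\begin{thm}[Casnati and Ekedahl {\cite[Theorem 2.1]{CE}}]\label{cethm}
Let $f:C\to S$ be finite, flat, and Gorenstein of degree six, and let $\cE$ be the kernel of the trace $f_*\omega_f\to\cO_S$. Then the multiplication map $\Sym^2\cE\to f_*\omega_f^{2}$ is surjective.
\end{thm}

The kernel $\cN$ of this map is the \emph{bundle of quadrics}. It has rank $9$ and commutes with base change. If a fiber of $f$ is $\on{Spec}R$, the fiber of $\cN$ consists of the symmetric bilinear forms $q$ on $R$ that satisfy $q(1,\cdot)=0$ and lie in the kernel of $\Sym^2R^*\to R^*\otimes_RR^*$. In particular $q(\epsilon,\epsilon)=0$ when $\epsilon$ is the idempotent of a reduced point.

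If $R$ is \'etale with idempotents $\epsilon_1,\dots,\epsilon_6$, put $q_{ii'}=q(\epsilon_i,\epsilon_{i'})$. The fiber of $\cN$ is then the space $V$ of symmetric $6\times6$ matrices with zero diagonal and zero row sums. The character of $V$ is
$$\chi(\gamma)=\#\{\text{two-element subsets preserved by }\gamma\}-\#\{\text{fixed points of }\gamma\},\qquad\gamma\in S_6.$$
Thus $\chi\ge-1$, and $\chi$ takes the values $3,1,0$ on $(12)$, $(12)(34)$, $(123)$. Where $f$ is \'etale we have $\cN=\VV\otimes\cO$ for a local system $\VV$ with fiber $V$. The next lemma is a special case of the description of syzygy bundles by Castryck, Vermeulen, and Zhao \cite{CVZ}.

\begin{lem}\label{lattice}
Suppose that $f$ is simply branched along a smooth divisor $\tau=0$. Let $\VV^+$ and $\VV^-$ be the eigenspaces of the local monodromy, of ranks $6$ and $3$. A section of $\VV\otimes\cO$ extends to a section of $\cN$ if and only if its $\VV^+$-component is bounded and its $\VV^-$-component is $O(|\tau|^{-1/2})$.
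\end{lem}

\begin{proof}
A local basis of $f_*\cO_C$ is $\epsilon_1+\epsilon_2$, $\sqrt\tau(\epsilon_1-\epsilon_2)$, $\epsilon_3,\dots,\epsilon_6$. A form $q$ extends exactly when its values on this basis are bounded. The nonzero values are among $2q_{12}$, $-2\tau q_{12}$, $q_{1i}+q_{2i}$, $\sqrt\tau(q_{1i}-q_{2i})$, and $q_{ii'}$, for $i,i'\ge3$.
\end{proof}

For the rest of this section and the next, $d=6$ and
$$n=6m-4$$
for a large integer $m$. Let $\cG$ be the stack of finite maps $f:C\to\PP^1$ of degree six from connected nodal curves of genus $g$. It is smooth of dimension $n$, with cotangent space $H^0(C,\Omega_f\otimes\omega_C)$. Deformations of $f$ are products of deformations of its germs at the points where it is not \'etale.

Write $\pi$ for the projection from the universal curve to $\cG$, and $p$ for the projection $\PP^1\times\cG\to\cG$. For a bundle $F$ on $\PP^1\times\cG$ put $\sD(F)=\det Rp_*F$. On the fibers of $p$ we have $\deg\cE=n/2$ and, by Lemma \ref{lattice} on the simply branched locus, $\deg\cN=3n/2$. So $\cN(-m)$ has Euler characteristic $3$ on each fiber.

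The classes of $\omega_\cG$ and $\sD(\cN)$ were computed with rational coefficients by Deopurkar and Patel \cite{DP}. We need an isomorphism of line bundles, with no torsion ambiguity.

\begin{prop}[The canonical bundle]\label{canonical}
There is an $\SL_2$-equivariant isomorphism $\phi:\sD(\cN(-m))^{-2}\to\omega_\cG$.
\end{prop}

\begin{proof}
We compute additively in $\on{Pic}\cG$. Put $z(F)=\det F|_{\{\infty\}\times\cG}$, so that $\sD(F(l))=\sD(F)+l\,z(F)$, and let $\zeta=z(\cE)$. We have $\det f_*\omega_f=\det\cE=(\det f_*\cO)^{-1}$. So the norm of $\omega_f$ is $(\det\cE)^2$, and $z(f_*\omega_f^2)=3\zeta$. Since $z(\Sym^2\cE)=6\zeta$, also $z(\cN)=3\zeta$.

Let $\lambda=\det R\pi_*\omega_\pi$, and let $\delta$ be the divisor of singular curves. Mumford's isomorphism \cite[Theorem 5.10]{Mumford} says that $\det R\pi_*\omega_\pi^2=13\lambda-\delta$. It remains valid on $\cG$: in codimension one the unstable curves arise by blowing up a smooth point of a fiber, and this lowers both sides by the corresponding boundary divisor. As $\omega_f=\omega_\pi\otimes f^*\cO(2)$, we obtain
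$$\sD(\cE)=\lambda+2\zeta,\qquad \sD(f_*\omega_f^2)=13\lambda-\delta+12\zeta.$$

The curves are connected, so $\cE$ is ample on the fibers of $p$. It therefore has a resolution $0\to\cA(-1)\to\cB\to\cE\to0$, where $\cA$ and $\cB$ are bundles on $\cG$ of ranks $n/2$ and $n/2+5$. Thus $\sD(\cE)=\det\cB$ and $\zeta=\det\cB-\det\cA$. The resolution
$$0\to(\textstyle\bigwedge^2\cA)(-2)\to(\cA\otimes\cB)(-1)\to\Sym^2\cB\to\Sym^2\cE\to0$$
gives
$$\sD(\Sym^2\cE)=\left(\tfrac n2+6\right)\det\cB-\left(\tfrac n2-1\right)\det\cA=7\,\sD(\cE)+(3m-3)\zeta.$$
Hence $\sD(\cN)=-6\lambda+\delta+(3m-1)\zeta$, and
$$\sD(\cN(-m))=-6\lambda+\delta-\zeta.$$

On the other hand $\det R\pi_*(\Omega_\pi\otimes\omega_\pi)=13\lambda-2\delta$, as in \cite[Section 2]{HM}. So
$$\omega_\cG=\det R\pi_*(\Omega_\pi\otimes\omega_\pi)-\det R\pi_*(f^*\Omega_{\PP^1}\otimes\omega_\pi)=(13\lambda-2\delta)-(\lambda-2\zeta)=-2\,\sD(\cN(-m)).$$
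Any such isomorphism is equivariant, because $\SL_2$ has no nonconstant invertible functions.
\end{proof}

We also need one explicit cover. Consider a fiber with algebra $R=\CC[\xi]/(\xi^3)\times\CC^3$, and let $\epsilon$ be the idempotent of the first factor. Define a functional on the fiber of $\cN$ by
$$\rho(q)=q(\epsilon,\xi^2).$$
Up to a scalar it is independent of the choice of $\xi$. To see that $\rho\ne0$, let $\psi_0,\psi_1,\psi_2\in R^*$ be the coefficients of $1,\xi,\xi^2$ in the first factor, and let $\psi$ be one of the coordinates on $\CC^3$. Then $\psi_1=\xi\psi_2$ and $\psi_0=\xi^2\psi_2$. So $q=\psi_2(\psi-\psi_0)+\psi_1^2$ lies in the fiber of $\cN$, and $\rho(q)=-1/2$.

The construction below, by linear sections of $\PP^2\times\PP^2$, is of the kind studied by Casnati \cite{Casnati}.

\begin{lem}[A cover with six triple points]\label{example}
Let $t_1,\dots,t_6\in\PP^1$ be distinct, and let $m=8\kappa-2$ with $\kappa\gg0$. There is a smooth cover $f_0\in\cG$ with the following properties.
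\begin{enumerate}
\item Its fiber over each $t_l$ is $\on{Spec}R$, and it is simply branched elsewhere.
\item $\cN(-m)\simeq\cO^3\oplus\cO(-1)^6$.
\item If $\rho_l$ is the functional on $H^0(\cN(-m))$ induced by $\rho$ at $t_l$, then $\rho_1,\rho_2,\rho_3$ are linearly independent, and so are $\rho_4,\rho_5,\rho_6$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\PP^1$ let $A=\cO^2\oplus\cO(-1)$ and $B=\cO^3$. Let $C\subset\PP(A)\times_{\PP^1}\PP(B)$ be the zero locus of four sections of $\cO(1,1)\otimes\cO(\kappa)$, where $\cO(1,1)$ has direct image $A\otimes B$. Suppose for now that $C$ is smooth and finite over $\PP^1$. Its fibers are linear sections of the Segre fourfold $\PP^2\times\PP^2\subset\PP^8$, which has degree six.

By adjunction $\omega_f=\cO(1,1)\otimes\cO(4\kappa-1)$. The Segre variety is arithmetically Cohen--Macaulay, and its ideal is generated by the $2\times2$ minors. So each fiber spans a $\PP^4$, and its quadrics are the restrictions of the minors. By the residue theorem, the linear forms on this $\PP^4$ give sections of $\omega_f$ of trace zero. Therefore
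$$\cE=\bigl((A\otimes B)/\cO(-\kappa)^4\bigr)(4\kappa-1),\qquad \cN=\textstyle\bigl(\bigwedge^2A\otimes\bigwedge^2B\bigr)(8\kappa-2).$$
The bundle $\cE$ is ample of degree $24\kappa-8=3m-2$, so $C$ is connected and lies in $\cG$. Since $\bigwedge^2A=\cO\oplus\cO(-1)^2$, we get (2). Moreover $H^0(\cN(-m))=v\otimes\bigwedge^2\CC^3$, where $v$ spans the trivial summand of $\bigwedge^2A$.

It remains to choose the four sections. A general linear section of the Segre variety of codimension three is an elliptic normal sextic. That curve has a hyperplane section of the form $3p_0+p_1+p_2+p_3$. So some linear section of codimension four is $\on{Spec}R$, and it gives a nonzero functional $\rho$ on $\bigwedge^2\CC^3\otimes\bigwedge^2\CC^3$. After translating by $\on{GL}_3\times\on{GL}_3$, the restriction of $\rho$ to $v\otimes\bigwedge^2\CC^3$ is any nonzero functional we like, up to a scalar. We prescribe the values of the four sections over $t_1,\dots,t_6$ so that (3) holds.

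For $\kappa\gg0$, the remaining freedom allows arbitrary values over any other point, and arbitrary first derivatives at the $t_l$. The quadruples of linear forms that meet the Segre variety non-transversally form an irreducible proper closed set, since the incidence variety of non-transverse points is irreducible. Its general member has a single simple tangency, as a divisor $2p_0+p_1+\dots+p_4$ on the elliptic sextic shows. So the quadruples whose intersection is infinite, or has at most four points, have codimension at least two. A general choice of sections avoids them away from the $t_l$. The resulting $C$ is smooth away from the six fibers by Bertini's theorem. It is smooth along them because they are curvilinear and the first derivatives are general.
\end{proof}

Finally, we recall how logarithmic forms detect Hodge numbers.

\begin{thm}[Deligne {\cite[Section 3.2]{Deligne}}]\label{deligne}
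Let $U$ be a smooth variety of dimension $N$, compactified by a normal crossings divisor. The space of $N$-forms with logarithmic poles is independent of the compactification, and maps isomorphically to $F^NH^N(U,\CC)$. If at most $q$ branches of the polar divisor of such a form pass through any point, then its class lies in $W_{N+q}$.
\end{thm}

The same is true for compactifications that are locally finite quotients of normal crossings pairs \cite[Section 1]{Steenbrink}. This covers the normalization of $\overline M_{0,n}$ in a finite \'etale cover of $M_{0,n}$.

\section{Logarithmic Forms on Sextic Hurwitz Spaces}

The goal of this section is the following bound.

\begin{thm}\label{sexticthm}
For all sufficiently large $n\equiv32\bmod48$ and all $j\ge0$, we have $\nu(6,n,j)\le6+j$.
\end{thm}

We will evaluate the three sections of $\cN(-m)$ at two triples of branch points, and multiply the two determinants. By Proposition \ref{canonical} this gives a top form. Its poles turn out to be logarithmic, and each pole involves one of the six chosen branch points, so at most six poles can meet. Most of the work lies in finding the order of $\phi$ along the boundary.

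\subsection{The boundary}
Let $X^\circ=\PGL_2\times U_{6,n,0}$ be the space of covers of the fixed line with ordered branch points. It is finite \'etale over the ordered configuration space, which we compactify by the Fulton--MacPherson space $\PP^1[n]$ \cite{FM}. The boundary has normal crossings, with a component $\delta_I$ for each $I\subset\{1,\dots,n\}$ with $|I|\ge2$. Along $\delta_I$ the points $z_a$, $a\in I$, collide. Put $\Lambda=\omega_{\PP^1[n]}(\sum\delta_I)$.

By Kawamata's covering lemma \cite[Theorem 17]{Kawamata} and Abhyankar's lemma, the normalization of $\PP^1[n]$ in $X^\circ$ has a smooth projective finite cover $X$ that is ramified to the same order $e$ over every $\delta_I$. We may take $e$ as divisible as we wish. For a prime divisor $D\subset X$ over $\delta_I$, write
$$i=|I|,\qquad \delta_D=eD,$$
and normalize $\ord_D$ so that a local equation of $\delta_I$ has order one. A top form on $X^\circ$ is a rational section of $\Lambda$ on $X$. It has at worst a logarithmic pole along the divisor under $D$ when $\ord_D\ge0$, and no pole when $\ord_D>0$.

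Choose $e$ divisible by $60$, and such that $\VV$ has trivial monodromy around each $\PP^1\times D$. Extend $\cN$ to the reflexive sheaf on $\PP^1\times X$ that equals $\VV\otimes\cO$ away from the graphs of the $z_a$ and is given by Lemma \ref{lattice} along them. A reflexive sheaf on a smooth variety is locally free outside codimension three. So $\cN$ is locally free over an open set $X_0\subset X$ whose complement has codimension at least two, and $\sD(\cN(-m))$ is a line bundle on $X_0$.

Near a general point of $D$ there are coordinates $(s,y)$ on $X$, with $y$ in a polydisc $Y$ and $D=\{s=0\}$, in which
$$z_a=t_0(y)+s^e\,y_a(y)\qquad(a\in I).$$
Here $t_0$ is the barycenter of these points, and the $y_a(y)$ are distinct. Let $\tau=t-t_0$, where $t$ is the coordinate on $\PP^1$.

\begin{lem}[Local weights]\label{weights}
Near $\tau=s=0$, the bundle $\cN$ has a basis $q_1,\dots,q_9$ satisfying
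$$q_\alpha(\theta^e\tau,\theta s,y)=\theta^{-ew_\alpha}q_\alpha(\tau,s,y)\qquad(\theta\in\CC^*)$$
for some $w_\alpha\in\frac1e\mathbb Z$, where fibers are compared by parallel transport. The $w_\alpha$ have mean $i/6$. The numbers $\exp(2\pi\sqrt{-1}\,w_\alpha)$ are the eigenvalues on $V$ of a product $\gamma$ of $i$ transpositions.
\end{lem}

\begin{proof}
The divisors $\tau=s^ey_a$, $a\in I$, are invariant under this action of $\CC^*$. So the germ of $\VV$ at $\tau=s=0$ extends to their complement in $\CC^2\times Y$. Let $\gamma$ be the monodromy around all the colliding points. The monodromy along an orbit in $\{s=0\}$ is $\gamma^e=1$, and so it is trivial along every orbit. Hence the action lifts to $\VV$ by parallel transport, and therefore to $\cN$.

Choose an eigenbasis of $\cN$ along the fixed locus, extend it, and average over the unit circle. This gives the $q_\alpha$, which form a basis over all of $\CC^2\times Y$ by homogeneity. By Lemma \ref{lattice}, $q_1\wedge\dots\wedge q_9$ is a unit times $\prod_{a\in I}(\tau-s^ey_a)^{-3/2}$ times a flat section. So $\sum w_\alpha=3i/2$. On $s=0$, the multivalued sections $\tau^{w_\alpha}q_\alpha$ are flat, which gives the last claim.
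\end{proof}

The $w_\alpha$ are locally constant in $y$, so they depend only on $D$. Boundary formulas of the same kind as the next one are known for the Hodge class \cite{KKZ} and for Maroni divisors \cite{GK}.

\begin{prop}[Order along the boundary]\label{order}
The map $\phi$ sends a local generator of $\sD(\cN(-m))^{-2}$ at the generic point of $D$ to a section of $\Lambda$ of order
$$c_D=\frac i2-1+\sum_{\alpha=1}^9\Bigl(w_\alpha-\frac i6\Bigr)^2.$$
\end{prop}

\begin{proof}
Let $c'_D$ be the actual order, so that $\sD(\cN(-m))^{-2}\simeq\Lambda(-\sum c'_D\delta_D)$ on $X_0$. We check that $c'_D=c_D$ when $i=2$, and then deduce the general case from a computation of degrees.

\emph{Step 1: two colliding points.} Let $I=\{a,b\}$. The local monodromies are two transpositions, which are equal, disjoint, or overlapping. In each case the family of covers extends to a map to $\cG$ at the generic point of $D$. The special fiber has, respectively, a node, two simple ramification points over one branch point, or a triple point. In the last case the local model is
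\begin{equation}\label{cusp}
t=t_0+\xi^3-3r^2\xi,\qquad z_a,z_b=t_0\mp2r^3.
\end{equation}
Our extension of $\cN$ agrees with the pullback from $\cG$, since both are reflexive and they agree in codimension one. A transverse coordinate on $\cG$ is $(z_a-z_b)^2$, $z_a-z_b$, or $r^2$, respectively. This gives the column $c'_D$ of the following table.
$$\begin{array}{l|l|c}
\text{transpositions}&w_1,\dots,w_9&c'_D\\ \hline
\text{equal}&1,1,1,0,0,0,0,0,0&2\\
\text{disjoint}&1,\frac12,\frac12,\frac12,\frac12,0,0,0,0&1\\
\text{overlapping}&\frac23,\frac23,\frac23,\frac13,\frac13,\frac13,0,0,0&\frac23
\end{array}$$
In the first two cases the monodromy is abelian. Then $\cN$ is a sum of line bundles generated by flat sections times products of $(t-z_a)^{-1/2}$ and $(t-z_b)^{-1/2}$, with multiplicities read off from $\chi$. In the third case, $V|_{S_3}$ is the sum of three trivial and three two-dimensional representations. Each of the latter contributes the trace-zero part of the dualizing sheaf of (\ref{cusp}). That has basis $1/(\xi^2-r^2)$, $\xi/(\xi^2-r^2)$, with weights $2/3$ and $1/3$. In every row $\sum(w_\alpha-1/3)^2=c'_D$, as required.

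\emph{Step 2: degrees on curves.} Let $B\subset X_0$ be a general complete intersection curve. It meets the boundary transversally at general points. In this step a divisor on $X$ stands for its degree on $B$. Let $h_a=z_a^*\cO(1)$, and let $\sigma_a\subset\PP^1\times B$ be the graph of $z_a$, so $\sigma_a^2=2h_a$. We claim that on $\PP^1\times B$,
\begin{equation}\label{ch2}
2\ch_2(\cN)=\frac32\sum_ah_a+\sum_D\Bigl(\sum_\alpha w_\alpha^2-\frac{3i}4\Bigr)\delta_D.
\end{equation}

We use the following remark twice. Suppose that two bundles on a smooth projective surface are identified outside a curve. Suppose that near each connected component of the curve the identification has the form $\bigoplus\cO\dashrightarrow\bigoplus\cO(G_\alpha)$, with the $G_\alpha$ supported on that component. Comparing both bundles with a common subsheaf shows that each component changes the class in $K$-theory by $\sum([\cO(G_\alpha)]-[\cO])$. So it changes $2\ch_2$ by $\sum G_\alpha^2$.

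At each point where branch points collide, blow up the ideal $(\tau,s^e)$. The exceptional Cartier divisor $G$ has $G^2=-e$. The strict transforms $\tilde\sigma_a$ are disjoint, and
$$\tilde\sigma_a^2=\sigma_a^2-\sum_{D:\,a\in I}\delta_D.$$
Pull everything back to a smooth projective surface, generically finite over this blow-up, on which $\VV$ is trivial and the divisors $G/e$ and $\tilde\sigma_a/2$ are integral. We divide intersection numbers by its degree.

Let $\cN'$ be the bundle that agrees with $\cN$ away from the divisors $G$, and equals $\bigoplus\cO(-w_\alpha G)\,q_\alpha$ near each of them. Then
$$2\ch_2(\cN')=2\ch_2(\cN)-\sum_D\sum_\alpha w_\alpha^2\,\delta_D.$$
By homogeneity, in the two charts of the blow-up $\cN'$ has the bases
$$s^{ew_\alpha}q_\alpha=q_\alpha(\tau/s^e,1,y)\qquad\text{and}\qquad\tau^{w_\alpha}q_\alpha=q_\alpha(1,s/\tau^{1/e},y).$$
So $\cN'$ is $V\otimes\cO$ away from the $\tilde\sigma_a$. Near $\tilde\sigma_a$ it is $(V^+\otimes\cO)\oplus(V^-\otimes\cO(\tilde\sigma_a/2))$, by Lemma \ref{lattice}. Hence $2\ch_2(\cN')=\frac34\sum\tilde\sigma_a^2$. The two expressions for $\ch_2(\cN')$ give (\ref{ch2}).

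Lemma \ref{lattice} also gives $c_1(\cN)=\frac32\sum\sigma_a$. By Grothendieck--Riemann--Roch,
$$-2\,\sD(\cN(-m))=-2\ch_2(\cN)+3(m-1)\sum_ah_a=\frac{n-5}2\sum_ah_a-\sum_D\Bigl(\sum_\alpha w_\alpha^2-\frac{3i}4\Bigr)\delta_D.$$
On $\PP^1[n]$ we have $h_a+h_b=\sum_{I\ni a,b}\delta_I$, and the canonical class is given by the blow-up formula. Thus
$$(n-1)\sum_ah_a=\sum_D\binom i2\delta_D,\qquad \Lambda=-2\sum_ah_a+\sum_D(i-1)\delta_D.$$
Substituting, we find
$$\Lambda+2\,\sD(\cN(-m))=\sum_D\Bigl(\frac i2-1-\frac{i^2}4+\sum_\alpha w_\alpha^2\Bigr)\delta_D=\sum_Dc_D\,\delta_D,$$
where the last equality uses that the $w_\alpha$ have mean $i/6$.

\emph{Step 3: conclusion.} By Step 2, the divisor $\sum(c_D-c'_D)\delta_D$ has degree zero on all general complete intersection curves. By the Hodge index theorem it is numerically trivial. By Step 1 it is supported on the divisors with $i\ge3$, and these are contracted by the generically finite map $X\to(\PP^1)^n$. The negativity lemma \cite[Lemma 3.39]{KM}, applied to the Stein factorization of this map, shows that the divisor is zero.
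\end{proof}

\subsection{The forms}
On $X^\circ$, the fiber over $z_a$ has a single double point. Let $\epsilon(a)$ be its idempotent, and define
$$\ell_a:z_a^*\cN\to\cO,\qquad \ell_a(q)=q(\epsilon(a),\epsilon(a)).$$
If sheets $1$ and $2$ meet at the double point, then $\ell_a(q)=2q_{12}$. In particular $\ell_a$ is compatible with parallel transport.

For an ordered triple $J$ of distinct indices, the $\ell_a$ define a map
$$Rp_*\cN(-m)\longrightarrow\bigoplus_{a\in J}z_a^*\cO(-m)$$
of perfect complexes of rank three. Locally the source is a complex $K^0\to K^1$ of bundles. The determinant of $K^0\to K^1\oplus\bigoplus z_a^*\cO(-m)$ is then a regular section
$$\Delta_J\in H^0\Bigl(X^\circ,\ \sD(\cN(-m))^{-1}\otimes\bigotimes_{a\in J}z_a^*\cO(-m)\Bigr).$$
Where $H^1(\cN(-m))=0$, it is the determinant of the three functionals $\ell_a$ on $H^0(\cN(-m))$.

Let $Q$ be an $\SL_2$-invariant section of $\cO(m)^{\boxtimes6}$ on $(\PP^1)^6$ that vanishes to order at least four along each diagonal. Then
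$$\Omega_Q=\phi\bigl(\Delta_{123}\,\Delta_{456}\,Q(z_1,\dots,z_6)\bigr)$$
is an invariant top form on $X^\circ$. Contracting it with a fixed basis of $\mathfrak{sl}_2$ gives a top form $\omega_Q$ on $U_{6,n,0}$.

\begin{prop}\label{poles}
On the normalization of $\overline M_{0,n}$ in $U_{6,n,0}$, the form $\omega_Q$ has at worst logarithmic poles. They lie over the divisors $\delta_{\{a,b\}}$ with $a\le6<b$. Consequently its class lies in $F^{n-3}\cap W_{n+3}$.
\end{prop}

\begin{proof}
A boundary divisor of $\overline M_{0,n}$ is indexed by a set $I$ with $2\le|I|\le n-2$, up to taking complements. So we may assume that $I$ contains $\mu\le3$ of the indices $1,\dots,6$. Near a general point of $\delta_I$, the space $\PP^1[n]$ is a product $\PGL_2\times\overline M_{0,n}$: use two points outside $I$ and one point in $I$ to define the first projection. It therefore suffices to prove, for $D$ over $\delta_I$, that $\ord_D\Omega_Q\ge0$, with strict inequality unless $i=2$ and $\mu=1$.

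For $a\notin I$, the map $\ell_a$ is regular along $D$. For $a\in I$, the function $\ell_a(q_\alpha)$ is homogeneous of degree $-ew_\alpha$ in $s$. Write $\max w_\alpha=i/6+x$. Multiplying $\ell_a$ by $s^{e(i/6+x)}$ makes it regular, so $\Delta_{123}\Delta_{456}$ has order at least $-\mu(i/6+x)$. Proposition \ref{order} now gives
\begin{equation}\label{bound}
\ord_D\Omega_Q\ \ge\ i\Bigl(\frac12-\frac\mu6\Bigr)-1+\sum_\alpha\Bigl(w_\alpha-\frac i6\Bigr)^2-\mu x+4\binom\mu2.
\end{equation}
One term of the sum is $x^2$, and $x^2-\mu x\ge-\mu^2/4$. We go through the cases.
\begin{itemize}
\item If $\mu=0$, the right side of (\ref{bound}) is $c_D$. This is positive, by the table if $i=2$ and by its formula if $i\ge3$.
\item If $\mu=2$ or $3$, it is at least $-1-\mu^2/4+4\binom\mu2>0$.
\item If $\mu=1$ and $i\ge4$, it is at least $i/3-5/4>0$.
\item If $\mu=1$ and $i=2$, it is $c_D-\max w_\alpha$. By the table this equals $1$, $0$, or $0$.
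\item If $\mu=1$ and $i=3$, number the weights so that $w_1$ is largest. The right side is at least $\sum_{\alpha\ge2}(w_\alpha-1/2)^2-1/4$. The permutation $\gamma$ has cycle type $(2)$, $(4)$, $(3,2)$, or $(2,2,2)$, and $\dim V^\gamma$ is $6$, $2$, $2$, or $6$. So some $w_\alpha$ with $\alpha\ge2$ is an integer, and the bound is nonnegative. If it were zero, seven of the weights would equal $1/2$. Then $\chi(\gamma)\le-5$, contradicting $\chi\ge-1$.
\end{itemize}
This proves the claims about poles. Two distinct divisors $\delta_{\{a,b\}}$ of $\overline M_{0,n}$ meet only if their index sets are disjoint. So at most six branches of the polar divisor pass through any point, and Theorem \ref{deligne} gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sexticthm}]
Write $n=48\kappa-16$, so that $m=8\kappa-2$. On $U_{6,n,j}$ consider the form
$$\omega=\omega_Q\wedge\bigwedge_{l=1}^jd\log\frac{(x_l-z_1)(z_3-z_2)}{(x_l-z_2)(z_3-z_1)}.$$
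Each of the last $j$ factors has class in $F^1\cap W_2$. By Proposition \ref{poles}, $\omega$ is a logarithmic form with class in $F^N\cap W_{N+6+j}$, where $N=n+j-3$. The same holds for its sum over $S_n$. By Theorem \ref{deligne}, it suffices to choose $Q$ so that this sum is a nonzero form.

Up to a nonzero constant, the sum corresponds to the form
\begin{equation}\label{sum}
\sum_{(a_1,\dots,a_6)}\phi\bigl(\Delta_{a_1a_2a_3}\Delta_{a_4a_5a_6}Q(z_{a_1},\dots,z_{a_6})\bigr)\wedge\bigwedge_{l=1}^j\frac{(z_{a_1}-z_{a_2})\,dx_l}{(x_l-z_{a_1})(x_l-z_{a_2})},
\end{equation}
where the sum runs over sextuples of distinct indices.

Choose $t_1,\dots,t_6\in\CC$ so that their $720$ orderings are distinct points of $M_{0,6}$, and take the cover $f_0$ of Lemma \ref{example}. Deform each of its triple points as in (\ref{cusp}), using the same parameter $r$ at all six. Keep the other branch points fixed, and fix general points $x_l$. We evaluate (\ref{sum}) along this family, in a trivialization of $\omega_\cG$ near $f_0$. The vanishing of $H^1(\cN(-m))$ persists near $f_0$, so the $\Delta_J$ are $3\times3$ determinants.

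If $z_a$ tends to a simple branch point of $f_0$, then $\ell_a$ stays bounded. Suppose instead that $z_a$ tends to $t_l$, with its ramification point at $\xi=\pm r$. Let $\epsilon$ be the idempotent of the three sheets that meet over $t_l$. The unramified point among these sheets over $z_a$ has idempotent
$$\epsilon'=\epsilon\,(\xi\mp r)^2/9r^2.$$
Since $\epsilon(a)=\epsilon-\epsilon'$ and $q(\epsilon',\epsilon')=0$, we have $\ell_a(q)=q(\epsilon,\epsilon)-2q(\epsilon,\epsilon')$. Hence
$$\lim_{r\to0}r^2\ell_a=-\tfrac29\rho_l$$
for both branch points that tend to $t_l$.

Multiply (\ref{sum}) by $r^{12}$ and let $r\to0$. A term survives only if each of $z_{a_1},\dots,z_{a_6}$ tends to one of the $t_l$. These six limits must be distinct, because $Q$ vanishes on the diagonals. So the limit is a nonzero multiple of
$$\sum_{\sigma\in S_6}\det(\rho_{\sigma1},\rho_{\sigma2},\rho_{\sigma3})\det(\rho_{\sigma4},\rho_{\sigma5},\rho_{\sigma6})\,Q(t_{\sigma1},\dots,t_{\sigma6})\prod_{l=1}^j\frac{t_{\sigma1}-t_{\sigma2}}{(x_l-t_{\sigma1})(x_l-t_{\sigma2})}.$$

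The invariant sections of $\cO(1)^{\boxtimes6}$ embed $M_{0,6}$ in $\PP^4$, as an open subset of the Segre cubic. If $m\ge739$, we may therefore choose a product of $m-20$ of them that vanishes at every ordering of the $t_l$ except the given one. Let $Q$ be this product times $\prod_{a<b\le6}(z_a-z_b)^4$. Only the term $\sigma=1$ remains, and it is nonzero by Lemma \ref{example}(3).
\end{proof}

\section{Adding a Sheet}

We now show that a marked point can be exchanged for an extra sheet, at a cost that does not depend on $n$.

\begin{thm}\label{sheetthm}
Let $d\ge3$. For some $M$ with $3\le M\le d+2$,
$$\nu(d+1,n+2M,j)\le\nu(d,n,j+1)+2M-1.$$
\end{thm}

We attach the new sheet by $2M$ branch points near the marked point, and take a residue as they collide. The difficulty is that summing over orderings of the branch points could cancel this residue. To rule that out we work with explicit Borel--Moore cycles. They are analogues of the Fox--Neuwirth cells used in \cite{ETW}.

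Let $U$ be a finite \'etale cover of $M_{0,N+3}$. A \emph{real cell} of $U$ is a connected component of the preimage of $M_{0,N+3}(\mathbb R)$. It is closed in $U$ and homeomorphic to $\mathbb R^N$. Once oriented, it has a class in $H_N^{BM}(U,\QQ)=H^N(U,\QQ)$.

\begin{lem}\label{cells}
The classes of the real cells span $H^N(U,\QQ)$.
\end{lem}

\begin{proof}
We use the standard stratification of a complexified real arrangement \cite{BZ}. The space $M_{0,N+3}$ is the complement in $\CC^N$ of the zero sets of the functions $y_a$, $y_a-1$, and $y_a-y_b$. For each of these functions, record the sign of its imaginary part, and, if that is zero, the sign of its real part. The resulting strata are relatively open convex sets, so they lift to $U$. The strata in the real locus have dimension $N$, and all others have larger dimension. So the complement of the real cells in $U$ has $H_N^{BM}=0$, and the long exact sequence of Borel--Moore homology gives the claim.
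\end{proof}

A real cell of $U_{d,n,j}$ can be described by a word. Place the points on $\mathbb{RP}^1$ and number the sheets over the upper half-plane. Going around the circle, write down the local monodromy at each branch point, and an inert letter $x_l$ at each marked point. The transpositions in this cyclic word have product one and generate a transitive group. Conversely, every such word, with its transpositions labeled by $1,\dots,n$, defines a real cell.

The closure of a real cell has a face over a given boundary stratum of $\overline M_{0,n+j}$ exactly when each cluster defining that stratum is a block of consecutive letters. There is then only one such face.

\begin{proof}[Proof of Theorem \ref{sheetthm}]
Let $U=U_{d,n,j+1}$, of dimension $N$. For $M\ge3$ let $U'=U_{d+1,n+2M,j}$, of dimension $N+2M-1$. We construct morphisms of mixed Hodge structures
$$R_M:T_{d+1,n+2M,j}(2M-1)\longrightarrow T_{d,n,j+1}$$
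and show that the images of $R_3,\dots,R_{d+2}$ span the target. A nonzero Hodge number $h^{N,q}$ of the target then gives a nonzero Hodge number $h^{N+2M-1,\,q+2M-1}$ of some $T_{d+1,n+2M,j}$, which proves the theorem.

\emph{Construction of $R_M$.} Group the last $2M$ indices into pairs $P_l=\{n+2l-1,n+2l\}$, for $1\le l\le M$, and put $I_l=P_1\cup\dots\cup P_l$. The $2M-1$ clusters
$$P_1,\dots,P_M,\ I_2,\dots,I_M$$
define an open boundary stratum of $\overline M_{0,n+2M+j}$ isomorphic to $M_{0,n+j+1}$. Consider its preimage in the normalization of $\overline M_{0,n+2M+j}$ in $U'$. Let $Z$ be the union of those components of the preimage near which the covers satisfy the following conditions.
\begin{itemize}
\item Each of the clusters has trivial total monodromy.
\item Outside a small disc around $I_M$, the cover is the disjoint union of a connected cover of degree $d$ and a single sheet $o$.
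\item Both points of $P_l$ have monodromy $(o\ \beta_l)$, where $\beta_1\ne\beta_2=\dots=\beta_M$.
\end{itemize}
By the first condition, the Dehn twists around the clusters fix these covers. So the normalization is \'etale over $\overline M_{0,n+2M+j}$ along $Z$.

Forgetting the sheet $o$, and replacing the cluster $I_M$ by a marked point $x_{j+1}$, defines a finite \'etale map $Z\to U$. Let $R_M$ be the iterated residue along $Z$ followed by the trace to $U$. It is $S_n$-equivariant, so it maps $S_{n+2M}$-invariant classes to $S_n$-invariant classes. In Borel--Moore homology the iterated residue is the iterated boundary map. So it sends a real cell to its face in $Z$, up to sign, and to zero if there is no such face.

\emph{Spanning.} Let $\Gamma$ be a real cell of $U$, with cyclic word $\mathsf w\,x_{j+1}$. By Lemma \ref{cells}, it is enough to show that $\sum_{\sigma\in S_n}\sigma[\Gamma]$ lies in the image of some $R_M$.

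Let $n_\beta$ be the number of letters of $\mathsf w$ that move sheet $\beta$. Number the sheets so that $n_1$ is largest. Then $n_1\ge2n/d>2$. There are $d$ values of $M$ in $\{3,\dots,d+2\}$, so we may choose one with
$$2M\notin\{n_2+2,\,n_3,\dots,n_d\}.$$
Let $\Gamma'$ be the real cell of $U'$ with cyclic word $\mathsf w\,\mathsf u$, where
$$\mathsf u=(o\ 2)^2\,(o\ 1)^{2M-2}$$
is a word of $2M$ letters, labeled $n+1,\dots,n+2M$ in order. This cell has a face in $Z$, which maps homeomorphically onto $\Gamma$.

In $\mathsf w\,\mathsf u$, sheet $1$ is moved by $n_1+2M-2>2M$ letters, sheet $2$ by $n_2+2$ letters, and each sheet $\beta$ with $3\le\beta\le d$ by $n_\beta$ letters. Therefore $o$ is the only sheet moved by exactly $2M$ letters.

Suppose that a relabeling $\sigma\Gamma'$, with $\sigma\in S_{n+2M}$, has a face in $Z$. Then the letters labeled by $I_M$ are exactly the letters that move some one sheet. That sheet must be $o$, so these letters form the block $\mathsf u$. The pairs $P_l$ consist of adjacent letters, so they are the consecutive pairs of $\mathsf u$. Since $M\ge3$, the condition on the $\beta_l$ forces $P_1$ to be the first pair. Since each $I_l$ is a block, $P_l$ is then the $l$-th pair. Hence $\sigma$ lies in $S_n\times(\mathbb Z/2)^M$, where the second factor exchanges the two labels within each pair.

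Every element of this subgroup preserves each of the $2M-1$ boundary divisors, so it commutes with the iterated residue. It acts on $Z$ compatibly with its action on $U$ through $S_n$. Therefore
$$R_M\Bigl(\sum_{\sigma\in S_{n+2M}}\sigma[\Gamma']\Bigr)=\pm2^M\sum_{\sigma\in S_n}\sigma[\Gamma].\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} and Corollary \ref{maincor}]
By Theorem \ref{sexticthm}, $\nu(6,n,d-6)\le d$ for infinitely many $n$. Apply Theorem \ref{sheetthm} in degrees $6,7,\dots,d-1$, using up one marked point each time. For each such $n$ we obtain $n'\ge n$ with
$$\nu(d,n',0)\le d+\sum_{d'=6}^{d-1}(2d'+3)=d^2+3d-48.$$
Lemma \ref{criterion} completes the proof.
\end{proof}

Simple branching is one of the ramification conditions allowed in the general stabilization theorem of \cite{LVW}. So that theorem, which is the motivic form of Bhargava's heuristics with local conditions, does not extend to any degree $d\ge6$. Our argument leaves two variants undecided.

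\begin{question}
Does stabilization also fail for all $d\ge6$ when arbitrary ramification is allowed, as in \cite[Theorem B]{LVW}? Does it fail in characteristic $p>d$?
\end{question}

For the first, we used that the simply branched Hurwitz space is affine in order to rule out cancellation in Lemma \ref{criterion}. Once the other ramification strata are added, their Hodge numbers might cancel ours. For the second, the Hodge--Deligne polynomial is not available, and one would need information about the slopes of Frobenius on the classes constructed here.

\end{document}
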